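\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.4in]{geometry}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{introthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{recollection}[theorem]{Recollection}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{warning}[theorem]{Warning}
\newtheorem{question}[theorem]{Question}
\newtheorem*{remark*}{Remark}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\A}{\mathbb{A}}
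\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\Ztr}{\ZZ_{\mathrm{tr}}}
\newcommand{\Zsym}{\ZZ_{\mathrm{sym}}}
\newcommand{\SCor}{\mathrm{SCor}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\QP}{\mathrm{QP}}
\newcommand{\DM}{\mathrm{DM}^{\mathrm{eff}}}
\newcommand{\gp}{\mathrm{gp}}
\newcommand{\Nis}{\mathrm{Nis}}
\newcommand{\Lmot}{L_{\mathrm{mot}}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\invp}{[\tfrac1p]}

\title{The motivic Dold--Thom theorem at the characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that over a perfect field of characteristic $p$ the motivic Eilenberg--Mac Lane spaces $K(\ZZ(n),2n)$, $n\geq 2$, admit no model by commutative monoid schemes. We also identify what symmetric powers compute instead: on a $\Gm$-suspension they invert the Frobenius, and on a double $\Gm$-suspension they invert $p$. Finally, we show that symmetric powers compute integral Suslin homology over a field $k$ of characteristic $p$ if and only if $[k:k^p]\leq p$.
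\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The Dold--Thom theorem \cite{DT} builds Eilenberg--Mac Lane spaces out of symmetric powers of spheres. Its algebraic counterpart, due to Suslin and Voevodsky (\cite[Theorem 6.8]{SV96}, \cite[Theorem 3.7]{VEM}), identifies the presheaf $\Ztr(X)$ of relative zero-cycles with the group completion of the monoid scheme $\coprod_d\Sym^dX$, provided that the exponential characteristic is inverted. This geometric model is the starting point for the computation of the motivic Steenrod algebra away from the characteristic \cite{VEM,HKO,Hu}.

At the characteristic, Bachmann and Hopkins have recently computed the Steenrod algebra by a method which avoids cycles. They single out as the principal difficulty that no comparable model of cycles by schemes is known in characteristic $p$ \cite[\S1.1]{BH}. Here we show that no such model exists, and we work out what becomes of the Dold--Thom theorem.

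Say that a motivic space \emph{has a monoid model} if it is equivalent to the group completion $M^\gp$ of a simplicial commutative monoid ind-scheme $M$. No smoothness or finiteness is required of $M$. Our main theorem is the following.

\begin{introthm}[Theorem \ref{main}]\label{intromain}
Let $k$ be a perfect field of characteristic $p$. For every simplicial commutative monoid ind-scheme $M$ over $k$ and every $j\geq0$, multiplication by $p$ is invertible on the double contraction $\pi_j^{\A^1}(M^\gp)_{-2}$. Moreover:
\begin{enumerate}
\item for an abelian group $A$ and $i>n\geq0$, the space $K(A(n),i)$ has a monoid model if and only if $n\leq 1$ or $A$ is a $\ZZ\invp$-module;
\item for a smooth projective $k$-scheme $X$, the space $\Ztr(X)$ has a monoid model if and only if $\dim X\leq1$.
\end{enumerate}
\end{introthm}

In particular the integral Dold--Thom theorem is false. Write $\Zsym(X)$ for the group completion of $\coprod_d\Sym^dX$. The correct statement for $\Gm$-suspensions involves a perfection of $X$.

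\begin{introthm}[Theorems \ref{suspensions} and \ref{projective}]\label{introDT}
Let $X$ be a quasi-projective scheme over a field $k$ of characteristic $p$. There are natural motivic equivalences
\begin{align*}
\Zsym(X_+\wedge\Gm)&\simeq\colim_e\Ztr\big(X^{(p^e)}_+\wedge\Gm\big),\\
\Zsym(X_+\wedge\Gm^{\wedge n})&\simeq\Ztr(X_+\wedge\Gm^{\wedge n})\invp\qquad(n\geq2),
\end{align*}
where the colimit is taken along the Frobenius of $X$. If $k$ is perfect, then for $n\geq1$
\[ \Sym^\infty\PP^n\simeq K(\ZZ(1),2)\times\prod_{j=2}^nK(\ZZ\invp(j),2j). \]
\end{introthm}

Thus the spectrum assembled from symmetric powers of motivic spheres is $H\ZZ\invp$. This explains why they have been of no use for mod $p$ operations (cf.\ the introduction of \cite{Hoy}). There is also a dual statement, which computes the $\Gm$-loops of $\Zsym(X)$ for arbitrary $X$ (Theorem \ref{loops}).

The discrepancy between $\Zsym$ and $\Ztr$ is visible only over sufficiently imperfect fields.

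\begin{introthm}[Theorem \ref{fields}]\label{introfields}
Let $k$ be a field of characteristic $p$. The comparison map
\[ H_*^{\mathrm{Sus}}(X,\ZZ)\to\pi_*\Hom\Big(\Delta_k^\bullet,\coprod_d\Sym^dX\Big)^\gp \]
is an isomorphism for all quasi-projective $k$-schemes $X$ if and only if $[k:k^p]\leq p$.
\end{introthm}

\begin{remark*}
It is well known that $\Zsym(X)$ and $\Ztr(X)$ differ as presheaves. Indeed, a cycle need not be defined over its Chow field \cite[\S I.4]{Kol}, and Rydh \cite{Ryd} describes the points of symmetric powers over a field as cycles with fractional multiplicities. This does not decide whether the difference survives $\A^1$-localization; by Theorem \ref{introfields}, it sometimes does not. Nor does it exclude models by other monoid schemes. These are the questions answered here.
\end{remark*}

We now outline the proofs. Following Deligne's construction of traces \cite[XVII, \S6.3]{SGA4}, a commutative monoid scheme has transfers along all maps to symmetric powers. In Section \ref{sec:cor} we organize these maps into a category slightly larger than that of finite correspondences.

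The larger category contains the Verschiebung $X^{(p)}\to\Sym^pX$ of \cite[VII$_{\mathrm A}$, \S4]{SGA3}. In Section \ref{sec:frob} we observe that the Verschiebung of $X\times\Gm$ is the tensor product of the \emph{inverse} Frobenius of $X$ with the Verschiebung of $\Gm$, and that the latter is homotopic to the identity on the reduced part of $\Gm$. So a single copy of $\Gm$ suffices to make everything else perfect. Once all variables but one have been perfected, fractional multiplicities disappear, and symmetric powers can be compared with cycles. Section \ref{sec:mot} deduces the statements about motivic spaces, and Section \ref{sec:comp} discusses what remains to be understood.

\subsection*{Conventions}

Throughout, $k$ is a field of characteristic $p>0$ with algebraic closure $\bar k$. We write $\QP$ for the category of quasi-projective $k$-schemes and $\Sm\subset\QP$ for the smooth ones. Presheaves are by default defined on $\Sm$. The relative Frobenius is denoted $F_X\colon X\to X^{(p)}$.

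Monoids are strictly commutative unless called $\mathbb{E}_\infty$. An \emph{ind-scheme} is a filtered colimit of presheaves on $\QP$ represented by arbitrary $k$-schemes. Group completions are formed sectionwise and levelwise; for commutative monoids this agrees with the homotopical group completion \cite{Qui}.

For a presheaf of (simplicial) abelian groups $\cF$, we write $C_*\cF(U)$ for the total complex of $\cF(U\times\Delta^\bullet)$ and $h_j\cF$ for its homology presheaves. A \emph{Suslin equivalence} is a map inducing isomorphisms on all $h_j$. Such a map is a motivic equivalence. We will often use that the two maps $C_*\cF(U\times\A^1)\to C_*\cF(U)$ given by $0,1\in\A^1$ are chain homotopic \cite[Lemma 2.18]{MVW}.

The \emph{contraction} $\cF_{-1}(U)$ is the kernel of the restriction $\cF(U\times\Gm)\to\cF(U\times\{1\})$, and $\cF_{-n}$ is its $n$-fold iterate. Being a natural direct summand, it commutes with $h_j$.

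\section{Correspondences}\label{sec:cor}

\subsection{Symmetric powers}

\begin{recollection}\label{quotients}
The quotient of $Y\in\QP$ by a finite group $G$ lies in $\QP$. It is a categorical quotient among all schemes, and its formation commutes with products over $k$ and with extension of the base field. As filtered colimits commute with finite limits, we have $M(Y/G)=M(Y)^G$ for every ind-scheme $M$.

For $X\in\QP$ we put $\Sym^dX=X^d/\Sigma_d$ and $\Sym X=\coprod_{d\geq0}\Sym^dX$. This is a monoid scheme, and $(\Sym X)(\Omega)=\NN[X(\Omega)]$ for every algebraically closed field $\Omega$ over $k$.
\end{recollection}

\begin{lemma}\label{free}
For $X\in\QP$ and a monoid ind-scheme $M$, every map $m\colon X\to M$ extends uniquely to a homomorphism $\Sym X\to M$.
\end{lemma}
\begin{proof}
On $\Sym^dX$ the extension must be $\sum_i\mathrm{pr}_i^*m\in M(X^d)^{\Sigma_d}$. That this defines a homomorphism can be checked after pullback along $X^{d+e}\to\Sym^dX\times\Sym^eX$, where it is clear.
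\end{proof}

\begin{definition}
For $X,Y\in\QP$, the group of \emph{symmetric correspondences}
\[ \SCor(X,Y)\subset\Hom\big(\ZZ[X(\bar k)],\ZZ[Y(\bar k)]\big) \]
is the subgroup generated by the maps induced by morphisms $X\to\Sym Y$. These groups are closed under composition by Lemma \ref{free}. They are closed under tensor product because of the natural maps
\[ \Sym^dY\times\Sym^eY'\to\Sym^{de}(Y\times Y'). \]
We obtain an additive symmetric monoidal category with $X\otimes Y=X\times Y$, and we write $\SCor$ for its idempotent completion. For $X\in\SCor$, we let $\Zsym(X)$ be the restriction of $\SCor(-,X)$ to smooth schemes.
\end{definition}

A morphism from a smooth scheme to a separated one is determined by its effect on $\bar k$-points. So for $U\in\Sm$ and $X\in\QP$ we have
\[ \Zsym(X)(U)=\Hom(U,\Sym X)^\gp, \]
as in the introduction.

\begin{recollection}[{\cite[\S6]{SV96}, \cite[\S2.1]{BV}}]\label{SV}
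Let $X\in\QP$, and let $U\in\Sm$ be connected. The group $\Ztr(X)(U)$ is free on the integral closed subschemes $Z\subset U\times X$ which are finite and surjective over $U$. Each $Z$ determines a morphism $U\to\Sym X$, whose value at a geometric point is the fiber of the cycle $Z$ there. The resulting map from effective cycles to $\Hom(U,\Sym X)$ is injective, and it becomes bijective after inverting $p$.

Thus finite correspondences are symmetric correspondences, compatibly with composition, and we have inclusions of presheaves with transfers
\[ \Ztr(X)\subset\Zsym(X)\subset\Ztr(X)\invp. \]
\end{recollection}

\begin{definition}
Let $\epsilon\colon\Gm\to\Gm$ be the constant map with value $1$. We write $\GG\in\SCor$ for the image of the idempotent $\id-\epsilon$. The presheaves $\Ztr(X\otimes\GG^{\otimes n})$ and $\Zsym(X\otimes\GG^{\otimes n})$ are the corresponding summands of $\Ztr(X\times\Gm^n)$ and $\Zsym(X\times\Gm^n)$.\footnote{In the introduction we used the more customary notation $X_+\wedge\Gm^{\wedge n}$ for $X\otimes\GG^{\otimes n}$.}
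\end{definition}

\subsection{Inseparable points}

We next locate $\Zsym(X)$ inside $\Ztr(X)\invp$. The answer is known (see \cite{Ryd} and \cite[\S I.4]{Kol}), but the proof is short and we include it.

\begin{definition}
Let $L/K$ be a finite extension in characteristic $p$, and let $L_s$ be the separable closure of $K$ in $L$. The \emph{exponent} $e(L/K)$ is the least $e$ with $L^{p^e}\subset L_s$. We put
\[ q(L/K)=[L:L_s]/p^{e(L/K)}\in p^{\NN}. \]
For a closed point $x$ of a $K$-scheme of finite type, we write $e(x)$ and $q(x)$ for the invariants of $K(x)/K$. For $Z$ as in Recollection \ref{SV}, we write $q(Z)=q(k(Z)/k(U))$.
\end{definition}

\begin{lemma}\label{q}
Let $L/K$ be a finite extension.
\begin{enumerate}
\item The number $q(L/K)$ is unchanged if $L$ is replaced by a finite separable extension, or if $K$ is replaced by a separable subextension.
\item If $L$ is generated over $L_s$ by one element, then $q(L/K)=1$.
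\item If $[K:K^p]\leq p$, then $q(L/K)=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $L'/L$ is separable, then $L'=L\otimes_{L_s}L'_s$, so the inseparable degree and the exponent are unchanged. Replacing $K$ by a separable subextension does not affect $L_s$. This gives (1). For (2), a generator has minimal polynomial $T^{p^e}-a$ over $L_s$, with $e$ the exponent. For (3), we have $[L_s:L_s^p]=[K:K^p]\leq p$, so the field $L\subset L_s^{1/p^e}$ has degree at most $p^e$ over $L_s$.
\end{proof}

\begin{proposition}\label{basis}
Let $X\in\QP$.
\begin{enumerate}
\item For a field $K$ over $k$, the monoid $(\Sym X)(K)$ is free on the cycles $[x]/q(x)$, where $x$ runs over the closed points of $X_K$.
\item For connected $U\in\Sm$, the group $\Zsym(X)(U)$ is free on the cycles $Z/q(Z)$, where $Z$ runs over the usual basis of $\Ztr(X)(U)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Over $\bar K$, the cycle $[x]/q(x)$ is $p^{e(x)}$ times the sum of the points above $x$. A $\bar K$-point of $\Sym X$ is $K$-rational if and only if it is Galois-invariant and rational over the separable closure. We may therefore assume in (1) that $K$ is separably closed. We must then show that a point $z=\sum m_xx$ of $\Sym^dX(\bar K)$ is $K$-rational if and only if $p^{e(x)}\mid m_x$ for all $x$.

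Choose an affine open $\Spec R\subset X_K$ containing the support of $z$. The ring $(R^{\otimes d})^{\Sigma_d}$ is spanned by the coefficients of the polynomials $(\sum_jt_jf_j)^{\otimes d}$ with $f_j\in R$. So $z$ is $K$-rational if and only if, for every finite family $(f_j)$, the polynomial
\[ P=\prod_x\ell_x^{m_x},\qquad\ell_x=\sum_jt_jf_j(x), \]
has coefficients in $K$. This certainly holds if $p^{e(x)}\mid m_x$ for all $x$.

For the converse, take $f_0=1$ and let $f_1,\dots,f_s$ generate $R$. The $\ell_x$ are then distinct and monic in $t_0$. For $N\gg0$, the polynomial $\ell_x^{p^N}$ has coefficients in $K$, and hence so does
\[ \gcd(P,\ell_x^{p^N})=\ell_x^{m_x}. \]
If $m_x=p^bm$ with $p\nmid m$, the coefficient of $t_0^{m_x-p^b}t_j^{p^b}$ in this polynomial is $mf_j(x)^{p^b}$ for $j\geq1$. It follows that $b\geq e(x)$.

For (2), apply (1) to $K=k(U)$. Together with Recollection \ref{SV}, it shows that $\Zsym(X)(U)$ is contained in the span of the $Z/q(Z)$. It also shows that each $Z/q(Z)$ defines a rational map from $U$ to some $\Sym^dX$. The composite of this rational map with multiplication by $q=q(Z)$ is a morphism. The map $q\colon\Sym^dX\to\Sym^{qd}X$ is finite, since its composite with the surjection $X^d\to\Sym^dX$ is. As $U$ is normal, the rational map is therefore a morphism.
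\end{proof}

\begin{corollary}\label{curves}
If $X\in\Sm$ has dimension at most $1$, then $\Zsym(X)=\Ztr(X)$.
\end{corollary}
\begin{proof}
Locally $X$ is \'etale over $\A^1$ or over $\Spec k$. So the residue field of a closed point of $X_K$ is separable over a simple extension of $K$, and Lemma \ref{q} applies.
\end{proof}

\begin{corollary}\label{MV}
For an elementary Nisnevich square in $\Sm$, given by $W\subset X$ and $X'\to X$, the complex
\[ 0\to\Zsym(W\times_XX')\to\Zsym(W)\oplus\Zsym(X')\to\Zsym(X)\to0 \]
is Nisnevich-locally exact.
\end{corollary}
\begin{proof}
By Lemma \ref{q}(1), the isomorphism of groups $\Ztr(X)(U)\to\Zsym(X)(U)$ given by $Z\mapsto Z/q(Z)$ is natural for \'etale maps in both $U$ and $X$. On the small Nisnevich site of any $U$, our complex is thus isomorphic to its analogue for $\Ztr$. That complex is locally exact by \cite[Proposition 4.3.9]{SV00}.
\end{proof}

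\subsection{From monoids to transfers}

A \emph{presheaf with symmetric transfers} is an additive presheaf of abelian groups on the full subcategory of $\SCor$ spanned by $\Sm$. It is in particular a presheaf with transfers. The next statement is a form of Deligne's trace \cite[XVII, \S6.3]{SGA4}.

\begin{proposition}\label{transfers}
For a monoid ind-scheme $M$, the presheaf $M^\gp$ has symmetric transfers, functorially in $M$.
\end{proposition}
\begin{proof}
Let $U,U'\in\Sm$ and $z\colon U\to\Sym U'$. For $m\in M(U')$, define $z^*m\in M(U)$ as the composite of $z$ with the homomorphism $\Sym U'\to M$ extending $m$. This is additive in $z$. By the uniqueness in Lemma \ref{free}, it is also additive in $m$, compatible with composition of correspondences, and natural in $M$. Now group complete in both variables.
\end{proof}

\section{Frobenius}\label{sec:frob}

\subsection{Inverting the Frobenius}

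Call $f_0,f_1\colon X\to Y$ in $\SCor$ \emph{homotopic}, written $f_0\simeq f_1$, if they are the restrictions to $0$ and $1$ of a map $h\colon X\otimes\A^1\to Y$. This is an equivalence relation, compatible with sums, composites, and tensor products.

\begin{remark}\label{homotopies}
Homotopic maps induce the same map $h_j\Zsym(X)\to h_j\Zsym(Y)$. Indeed, $z\mapsto h\circ(z\otimes\id_{\A^1})$ is a map of presheaves $\Zsym(X)\to\Zsym(Y)(-\times\A^1)$ which restricts to the two maps in question.

Dually, let $\cF$ be a simplicial presheaf with symmetric transfers. Then $h_j\cF$ has symmetric transfers and is homotopy invariant. It therefore identifies homotopic maps between summands of smooth schemes. Note also that $(h_j\cF)_{-n}(U)=h_j\cF(U\otimes\GG^{\otimes n})$.
\end{remark}

\begin{recollection}[{\cite[VII$_{\mathrm A}$, \S4]{SGA3}}]\label{V}
For $X\in\QP$ there is a natural morphism $V_X\colon X^{(p)}\to\Sym^pX$ such that $V_X\circ F_X$ is the diagonal. For $X=\Spec R$, it is given by the ring map
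\[ (R^{\otimes p})^{\Sigma_p}\to\widehat H^0(C_p,R^{\otimes p})\cong R^{(p)}, \]
where the isomorphism matches $r^{\otimes p}$ with $r\otimes1$. Since $F_X$ is bijective on $\bar k$-points, as a symmetric correspondence we have
\[ V_X=p\cdot F_X^{-1}\colon\ZZ[X^{(p)}(\bar k)]\to\ZZ[X(\bar k)]. \]
\end{recollection}

The factor $p$ above does not depend on the dimension of $X$. By contrast, for $X$ smooth of dimension $d$, the transpose of the graph of $F_X$ is $p^d\cdot F_X^{-1}$.

We identify $\Gm^{(p)}$ with $\Gm$ and put $\psi=V_{\Gm}$, so that $\psi[x]=p[x^{1/p}]$.

\begin{lemma}\label{psi}
The correspondence $\psi$ commutes with $\epsilon$, and the endomorphism of $\GG$ which it induces is homotopic to the identity.
\end{lemma}
\begin{proof}
We have $\psi\epsilon=p\epsilon=\epsilon\psi$. For $(x,s)\in\Gm\times\A^1$, the polynomial
\[ (1-s)(T^p-x)+s(T-x)(T-1)^{p-1} \]
is monic of degree $p$ in $T$ and has constant term $-x$. Its zero locus thus defines a morphism $\Gm\times\A^1\to\Sym^p\Gm$. This is a homotopy from $\psi$ to $\id+(p-1)\epsilon$, and $\epsilon$ vanishes on $\GG$.
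\end{proof}

All of our results rest on the following proposition.

\begin{proposition}\label{key}
For $X\in\QP$, the following maps are homotopy equivalences in $\SCor$:
\begin{enumerate}
\item $F_X\otimes\id\colon X\otimes\GG\to X^{(p)}\otimes\GG$;
\item multiplication by $p$ on $X\otimes\GG^{\otimes n}$, for $n\geq2$.
\end{enumerate}
\end{proposition}
\begin{proof}
Although $F_X^{-1}$ is not in general a symmetric correspondence, Recollection \ref{V} shows that
\[ F_X^{-1}\otimes\psi=V_{X\times\Gm} \]
is one. It commutes with $\id\otimes\epsilon$, so it induces a map $X^{(p)}\otimes\GG\to X\otimes\GG$. The composite of this map with $F_X\otimes\id$, in either order, is $\id\otimes\psi$. By Lemma \ref{psi} this proves (1).

For (2) it suffices to treat $\GG^{\otimes2}$. We have
\[ p\cdot V_{\Gm^2}=\psi\otimes\psi. \]
The groups of symmetric correspondences are torsion-free, so $V_{\Gm^2}$ commutes with $\epsilon\otimes\id$ and $\id\otimes\epsilon$, and it induces an endomorphism of $\GG^{\otimes2}$. By Lemma \ref{psi} this endomorphism is a homotopy inverse to $p$.
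\end{proof}

\begin{corollary}\label{contractions}
Let $\cF$ be a simplicial presheaf with symmetric transfers. Then for all $j$:
\begin{enumerate}
\item the presheaf $(h_j\cF)_{-1}$ sends $F_U$ to an isomorphism for every $U\in\Sm$;
\item multiplication by $p$ is invertible on $(h_j\cF)_{-n}$ for $n\geq2$.
\end{enumerate}
\end{corollary}
\begin{proof}
Combine Proposition \ref{key} with Remark \ref{homotopies}.
\end{proof}

\subsection{Perfecting the simplices}

By Lemma \ref{q}(3), there are no fractional multiplicities over a field $E$ with $[E:E^p]\leq p$. The function fields of the simplices $\Delta^m_E$ eventually violate this bound, but they may be perfected at no cost.

\begin{proposition}\label{tower}
Let $U_0\leftarrow U_1\leftarrow\cdots$ be a tower of dominant maps between connected objects of $\Sm$, and suppose that the field $E=\colim_ek(U_e)$ satisfies $[E:E^p]\leq p$. Then for all $X\in\QP$ and all $j$, the map
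\[ \colim_eh_j\Ztr(X)(U_e)\to\colim_eh_j\Zsym(X)(U_e) \]
is an isomorphism.
\end{proposition}
\begin{proof}
Put $\cQ=\Zsym(X)/\Ztr(X)$ and $D=\colim_eC_*\cQ(U_e)$. We must show that $D$ is acyclic. Let $\Phi$ be the endomorphism of $\Delta^\bullet$ given by
\[ \Phi(t_0,\dots,t_m)=(t_0^p,\dots,t_m^p). \]
By Lemma \ref{Phi} below, $\Phi^*$ induces the identity on the homology of $D$. It is thus enough to see that every element of $D$ is killed by a power of $\Phi^*$.

Let $z\in\Zsym(X)(U_e\times\Delta^m)$. Consider the tower of schemes $U_{e+N}\times\Delta^m$, with transition maps given by $\Phi$ on the second factor. Let $z_N$ be the pullback of $z$ to the $N$th stage, and let $K_N$ be the function field of that stage. Then
\[ K_\infty=\colim_NK_N=E(t_1^{1/p^\infty},\dots,t_m^{1/p^\infty}), \]
so $[K_\infty:K_\infty^p]\leq p$. By Proposition \ref{basis}(1) and Lemma \ref{q}(3), the restriction of $z$ to $K_\infty$ is a zero-cycle on $X_{K_\infty}$ with integer coefficients. Any such cycle is the base change of a zero-cycle with integer coefficients over some $K_N$. As base change of cycles is injective, that cycle is the generic fiber of $z_N$. Hence $z_N$ lies in $\Ztr(X)$, as desired.
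\end{proof}

The proof above used the following standard homotopy.

\begin{lemma}\label{Phi}
For any presheaf of abelian groups $\cF$, the map $\Phi^*$ induces the identity on $h_j\cF$.
\end{lemma}
\begin{proof}
The structure maps of $\Delta^\bullet$ are linear with coefficients in $\Fp$. So $\Phi$ is cosimplicial, and so is the map
\[ \A^1\times\Delta^\bullet\to\Delta^\bullet,\qquad(s,t)\mapsto(1-s)t+s\Phi(t). \]
The latter induces a chain map $C_*\cF(U)\to C_*\cF(U\times\A^1)$ whose restrictions to $0$ and $1$ are $\id$ and $\Phi^*$.
\end{proof}

\subsection{Comparison with cycles}

\begin{theorem}\label{suspensions}
Let $X\in\QP$.
\begin{enumerate}
\item In the diagram
\[ \Zsym(X\otimes\GG)\to\colim_e\Zsym(X^{(p^e)}\otimes\GG)\leftarrow\colim_e\Ztr(X^{(p^e)}\otimes\GG), \]
the first map is a Suslin equivalence and the second is an isomorphism.
\item For $n\geq2$, the inclusion
\[ \Zsym(X\otimes\GG^{\otimes n})\to\Ztr(X\otimes\GG^{\otimes n})\invp \]
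is a Suslin equivalence.
\end{enumerate}
\end{theorem}
\begin{proof}
The first map in (1) is a Suslin equivalence by Proposition \ref{key}(1) and Remark \ref{homotopies}, since $h_j$ commutes with filtered colimits. The second map is injective by Recollection \ref{SV}.

For surjectivity, let $U\in\Sm$ be connected with function field $K$, and let $z\in\Zsym(X\times\Gm)(U)$. Let $y$ be one of the finitely many closed points of $(X\times\Gm)_K$ in the support of $z$, and let $x$ be its projection to $X_K$. The image of $y$ in $(X^{(p^e)}\times\Gm)_K$ has residue field generated over $K\cdot K(x)^{p^e}$ by the coordinate of $\Gm$. For $e\geq e(x)$, the field $K\cdot K(x)^{p^e}$ is separable over $K$, so this image has $q=1$ by Lemma \ref{q}(2). By Proposition \ref{basis}, the image of $z$ therefore lies in $\Ztr(X^{(p^e)}\times\Gm)(U)$ for $e\gg0$. Passing to summands gives (1).

By Recollection \ref{SV}, the target in (2) is obtained from the source by inverting $p$. By Proposition \ref{key}(2), multiplication by $p$ is already a Suslin equivalence on the source.
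\end{proof}

For $k$ perfect and $U\in\Sm$, the Frobenius gives a tower $U\leftarrow U^{(p^{-1})}\leftarrow U^{(p^{-2})}\leftarrow\cdots$ in $\Sm$ whose limit is the perfection of $U$. We write $\cF_{\mathrm{perf}}(U)=\colim_e\cF(U^{(p^{-e})})$.

\begin{theorem}\label{loops}
Let $k$ be perfect and $X\in\QP$. For all $j$ there are natural isomorphisms
\begin{align*}
h_j\Zsym(X)_{-1}&\cong\big(h_j\Ztr(X)_{-1}\big)_{\mathrm{perf}},\\
h_j\Zsym(X)_{-n}&\cong h_j\Ztr(X)_{-n}\invp\qquad(n\geq2).
\end{align*}
\end{theorem}
\begin{proof}
Consider the maps
\[ h_j\Zsym(X)_{-1}\to\big(h_j\Zsym(X)_{-1}\big)_{\mathrm{perf}}\leftarrow\big(h_j\Ztr(X)_{-1}\big)_{\mathrm{perf}}. \]
The first is an isomorphism by Corollary \ref{contractions}(1). On a connected $U$, the second is a direct summand of the map of Proposition \ref{tower} for the tower $U^{(p^{-e})}\times\Gm$. Here $E$ is a rational function field in one variable over the perfect closure of $k(U)$, so the proposition applies.

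The statement for $n\geq2$ follows from Corollary \ref{contractions}(2) and Recollection \ref{SV}.
\end{proof}

\begin{theorem}\label{fields}
The following are equivalent:
\begin{enumerate}
\item $[k:k^p]\leq p$;
\item $h_j\Ztr(X)(k)\to h_j\Zsym(X)(k)$ is an isomorphism for all $X\in\QP$ and all $j$;
\item this map is an isomorphism for $X=\Gm^2$ and $j=0$.
\end{enumerate}
\end{theorem}
\begin{proof}
Proposition \ref{tower}, applied to the constant tower $\Spec k$, shows that (1) implies (2). Clearly (2) implies (3).

Now assume (3). We have $h_0\Ztr(\GG^{\otimes2})(k)=K_2^M(k)$ by \cite[Theorem 5.1]{MVW}, so this group is $p$-divisible by Theorem \ref{suspensions}(2). The homomorphism
\[ K_2^M(k)\to\Omega^2_{k/\Fp},\qquad\{a,b\}\mapsto\frac{da}a\wedge\frac{db}b \]
therefore vanishes. Its image spans the target over $k$, so $\dim_k\Omega^1_{k/\Fp}\leq1$, which is (1).
\end{proof}

\section{Motivic spaces}\label{sec:mot}

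In this section $k$ is perfect.

\subsection{The main result}

\begin{recollection}\label{Voev}
We use the following theorems of Voevodsky.\footnote{They are usually stated for presheaves on all smooth separated schemes. A homotopy invariant presheaf with transfers on $\Sm$ extends to such a presheaf: take $h_0$ of its left Kan extension. So restricting to $\Sm$ is harmless.} If $\cF$ is a homotopy invariant presheaf with transfers, then the Nisnevich cohomology of $\cF_\Nis$ is homotopy invariant \cite[Theorem 13.8]{MVW}, and $(\cF_\Nis)_{-1}\cong(\cF_{-1})_\Nis$ \cite[Proposition 23.5]{MVW}.

It follows that the motivic localization $\Lmot\cF$ of a simplicial presheaf with transfers is the Nisnevich localization of $\cF(-\times\Delta^\bullet)$. It depends only on the image of $\cF$ in $\DM(k)$, and
\[ \pi_j^{\A^1}(\cF)_{-n}\cong\big((h_j\cF)_{-n}\big)_\Nis. \]

For $i\geq n$, the space $K(A(n),i)$ is obtained in this way from the complex $A\otimes\Ztr(\GG^{\otimes n})[i-n]$. By the cancellation theorem \cite{VC},
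\[ \pi_{i-n}^{\A^1}(K(A(n),i))_{-n}\cong A. \]
Finally, the motive of $\PP^n$ is $\bigoplus_{j=0}^n\ZZ(j)[2j]$, compatibly with the standard inclusions $\PP^{n-1}\subset\PP^n$ \cite[Corollary 15.5]{MVW}.
\end{recollection}

\begin{theorem}\label{main}
For a simplicial monoid ind-scheme $M$, multiplication by $p$ is invertible on $\pi_j^{\A^1}(M^\gp)_{-n}$ for all $j\geq0$ and $n\geq2$. Moreover:
\begin{enumerate}
\item for $i>n\geq0$, the space $K(A(n),i)$ has a monoid model if and only if $n\leq1$ or $A$ is a $\ZZ\invp$-module;
\item for $X$ smooth and projective, the space $\Ztr(X)$ has a monoid model if and only if $\dim X\leq1$.
\end{enumerate}
\end{theorem}
\begin{proof}
The first statement follows from Proposition \ref{transfers}, Corollary \ref{contractions}(2), and Recollection \ref{Voev}. For $j\geq1$, the sheaf of groups $\pi_j^{\A^1}(M^\gp)$ depends only on the underlying motivic space; the base point is immaterial, as $\Lmot M^\gp$ is a group. Taking $j=i-n$ then gives the ``only if'' direction of (1).

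For the ``if'' direction, let $B$ be a pointed simplicial set whose reduced homology is $A$, placed in degree $i-n$. Let $G$ be the simplicial mapping cone of $\{1\}_+\to(\Gm)_+$. In each degree $m$, the smash product $B\wedge G^{\wedge n}$ has the form $(Y_m)_+$, with $Y_m$ a disjoint union of tori. Let $M_m$ be the filtered colimit of $\Sym Y$ over the finite unions $Y$ of components of $Y_m$. Sending the base point to $0$, we obtain a simplicial monoid ind-scheme $M$. By the Eilenberg--Zilber theorem,
\[ M^\gp\simeq A\otimes\Zsym(\GG^{\otimes n})[i-n]. \]
We may replace $\Zsym$ by $\Ztr$ here: by Corollary \ref{curves} if $n\leq1$, and by Recollection \ref{SV} if $A$ is a $\ZZ\invp$-module.

The ``if'' direction of (2) is Corollary \ref{curves}. Conversely, suppose that $X$ has a component $X'$ of dimension $d\geq2$, and choose a finite surjective map $f\colon X'\to\PP^d$. The graph of $f$ and its transpose give maps
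\[ \Ztr(\PP^d)\to\Ztr(X)\to\Ztr(\PP^d), \]
the second being zero on the other components, whose composite is $\deg f$. Pass to the summand $\ZZ(d)[2d]$ of the motive of $\PP^d$, and apply $\pi_d^{\A^1}(-)_{-d}(k)$. This yields homomorphisms
\[ \ZZ\to\pi_d^{\A^1}(\Ztr(X))_{-d}(k)\to\ZZ \]
with composite $\deg f\neq0$. So the middle group is not $p$-divisible, and $\Ztr(X)$ has no monoid model.
\end{proof}

Omitting the group completion does not produce any further models of Eilenberg--Mac Lane spaces, by the following standard fact.

\begin{lemma}\label{connected}
If $M$ is an $\A^1$-connected presheaf of simplicial monoids, then $M\to M^\gp$ is a motivic equivalence.
\end{lemma}
\begin{proof}
The functor $\Lmot$ preserves finite products, so it preserves $\mathbb{E}_\infty$-monoids and grouplike $\mathbb{E}_\infty$-monoids. The sheaf $\Lmot M$ is connected, hence grouplike. Thus $\Lmot M$ and $\Lmot M^\gp$ both corepresent the functor $\Map_{\mathbb{E}_\infty}(M,-)$ on grouplike $\mathbb{E}_\infty$-monoids in motivic spaces.
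\end{proof}

\subsection{Projective spaces}

\begin{construction}\label{S}
The $\infty$-category $\DM(k)$ is obtained from the derived category of presheaves with transfers by imposing $\A^1$-invariance and Nisnevich excision (see e.g.\ \cite{BV}). The assignment $X\mapsto\Zsym(X)$ is an additive functor from finite correspondences to $\DM(k)$. It is $\A^1$-invariant by Remark \ref{homotopies}, and it satisfies excision by Corollary \ref{MV}. It therefore extends to a colimit-preserving functor
\[ S\colon\DM(k)\to\DM(k). \]
By Corollary \ref{curves} and Theorem \ref{suspensions}(2), we have $S(\ZZ(j))\simeq\ZZ(j)$ for $j\leq1$ and $S(\ZZ(j))\simeq\ZZ\invp(j)$ for $j\geq2$.
\end{construction}

We write $\Sym^\infty\PP^n$ for the colimit of the $\Sym^d\PP^n$ along addition of a rational base point $x_0\in\PP^1\subset\PP^n$, and we regard it as a presheaf on $\Sm$.

\begin{theorem}\label{projective}
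For $n\geq1$ there is an equivalence of motivic spaces
\[ \Sym^\infty\PP^n\simeq K(\ZZ(1),2)\times\prod_{j=2}^nK(\ZZ\invp(j),2j). \]
The inclusion $\Sym^\infty\PP^1\to\Sym^\infty\PP^n$ induces an isomorphism on the mod $p$ motivic cohomology of these spaces.
\end{theorem}
\begin{proof}
The group completion of $\Sym^\infty\PP^n$ is $\Zsym(\PP^n)/\ZZ x_0$. In $\DM(k)$ this is $S(\bigoplus_{j=1}^n\ZZ(j)[2j])$, whose underlying space is the stated product by Construction \ref{S}. By Lemma \ref{connected}, the first claim thus follows once we know that $\Sym^d\PP^n$ is $\A^1$-connected.

A presheaf surjects locally onto its $\pi_0^{\A^1}$ \cite[\S2, Corollary 3.22]{MV}, and $\pi_0^{\A^1}$ is trivial as soon as it is trivial on function fields \cite[Lemma 6.1.3]{Mor}. So it suffices to join any $z\in\Sym^d\PP^n(K)$ to $dx_0$ by a chain of affine lines over $K$. Let $\Gm$ act on $\PP^n$ with distinct weights. By properness, the orbit map of $z$ extends to $\A^1_K$. Its value at $0$ is a sum of coordinate points, as can be checked over $\bar K$. Each of these points can be moved to $x_0$ along a line.

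For the second claim, let $j\geq2$. The stalks of $K(\ZZ\invp(j),2j)$ are connected simplicial $\ZZ\invp$-modules, so they have the $\Fp$-homology of a point. The projection to $K(\ZZ(1),2)$ is therefore an $\Fp$-homology equivalence on stalks. Hence it induces an isomorphism on cohomology with coefficients in any complex of Nisnevich sheaves of $\Fp$-modules. Its restriction to $\Sym^\infty\PP^1$ is an equivalence, which gives the claim.
\end{proof}

\section{Complements}\label{sec:comp}

\begin{warning}
Theorem \ref{main} concerns schemes which carry an addition law. Every motivic space is equivalent to some simplicial scheme, so some such structure must be imposed. Strictness of the addition is used in Lemma \ref{free}, to descend from $X^d$ to the quotient scheme $\Sym^dX$. The model of \cite{BH}, which is built from homotopy coherent transfers and norms along finite \'etale maps, is not of this kind.
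\end{warning}

\begin{remark}
Cycles of positive dimension do not help. The Chow varieties of $r$-cycles on a projective variety form a monoid scheme under multiplication of Chow forms, so Theorem \ref{main} applies to them, and to any simplicial monoid built out of them.
\end{remark}

\begin{remark}
Theorems \ref{suspensions}(2) and \ref{fields} together show that $H^i(k,\ZZ(n))$ is uniquely $p$-divisible whenever $n\geq2$ and $[k:k^p]\leq p$. This is a special case of the theorem of Geisser and Levine \cite{GL}, which was not used above, and so it provides an independent check on the two statements.
\end{remark}

\subsection{Outlook}

Theorem \ref{suspensions} describes the functor $S$ on Tate twists, and Theorem \ref{loops} describes the contractions of $\Zsym(X)$ for all $X$. We have not computed $S$ on birational motives, such as the birational part of the motive of a surface. Proposition \ref{tower} controls it only over fields $K$ with $[K:K^p]\leq p$. We do not know whether these fields suffice.

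\begin{question}
Let $k$ be perfect, and let $\cF$ be a homotopy invariant Nisnevich sheaf of $\Fp$-modules with symmetric transfers. If $\cF(K)=0$ for all fields $K$ over $k$ with $[K:K^p]\leq p$, must $\cF$ vanish?
\end{question}

Ordinary transfers are not enough for this, as the sheaf $K_2^M/p$ shows.

\end{document}
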